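\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eqdef}{\overset{def}{=}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Global existence for generic quadratic dispersive systems in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quasilinear dispersive systems in dimension 3, with a quadratic nonlinearity and arbitrary smooth dispersion relations. We prove that, if the dispersion relations are generic, small, smooth and localized data give global solutions, which decay at an integrable rate and scatter. We assume no rotational symmetry, convexity, null structure or separation of resonances. Linear waves may have caustics, and space-time resonances may be degenerate. The result applies in particular to almost every system of anisotropic Klein-Gordon equations.
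\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

This article deals with small solutions of
\begin{equation}\label{system}
\left\{\begin{array}{l}
\partial_t u_j=i\omega_j(D)u_j+\mathcal N_j(u),\qquad j=1,\dots,n,\\
u(t=0)=u_0,
\end{array}\right.
\end{equation}
where $u(t,x)\in\mathbb C^n$ and $(t,x)\in[0,\infty)\times\R^3$. Call a smooth function \emph{tempered} if, for some $C$, the function and each of its derivatives are $O(\jb{\cdot}^C)$. The dispersion relations $\omega_j$ are real and tempered. Each $\mathcal N_j$ is a finite sum of pseudo-products
$$
T_m(v,w)\eqdef\cF^{-1}\int m(\xi,\eta)\widehat v(\eta)\widehat w(\xi-\eta)\,d\eta ,
$$
where $m$ is tempered and $v,w$ are components of $u$ or $\bar u$. The nonlinearity may thus lose derivatives, and we ask that the usual energy method apply.

\medskip\noindent
{\bf (E)} \emph{There exists $N_0$ such that, for every large integer $N$, data which are small in $H^N$ give a unique local solution in $\mathcal C_tH^N$. This solution can be continued as long as it remains small in $H^N$, and it satisfies}
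\begin{equation}\label{energy}
\|u(t)\|_{H^N}^2\lesssim\|u_0\|_{H^N}^2+\int_0^t\|u(s)\|_{W^{N_0,\infty}}\|u(s)\|_{H^N}^2\,ds.
\end{equation}

For instance, (E) holds for any choice of the $\omega_j$ if $\mathcal N(u)=\sum_aS^a(u)\partial_au+q(u)$, where $q$ is quadratic and the $S^a(u)$ are symmetric matrices on $\mathbb C^n=\R^{2n}$ depending linearly on $u$. Indeed $i\omega_j(D)$ is skew-adjoint and commutes with derivatives, so it does not affect the theory of symmetric hyperbolic systems~\cite{Ka}.

A second example is the system of anisotropic Klein-Gordon equations
\begin{equation}\label{KG}
\big(\partial_t^2-\nabla\cdot G_j\nabla+m_j^2\big)w_j=\sum_{k,a,b}g_{jk}^{ab}(w,\partial w)\,\partial_a\partial_bw_k+q_j(w,\partial w).
\end{equation}
Here $w$ is real, $m_j>0$, the matrices $G_j$ are positive definite, $a,b\in\{1,2,3\}$, the $q_j$ are quadratic, and the $g^{ab}_{jk}$ are linear, and symmetric in $(j,k)$ and in $(a,b)$. It takes the form~(\ref{system}) with
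\begin{equation}\label{KGomega}
\omega_j(\xi)=\sqrt{m_j^2+\xi\cdot G_j\xi},\qquad u_j=\partial_tw_j+i\omega_j(D)w_j .
\end{equation}
Property (E) is proved as in~\cite[Section 2]{IP}, replacing $c_j^2|\nabla w_j|^2$ by $\nabla w_j\cdot G_j\nabla w_j$ in the energy.

Small solutions of~(\ref{system}) need not be global, as $\partial_tu=u^2$ shows. We will prove that this is exceptional: for generic dispersion relations, they are global whatever the nonlinearity.

\subsection{Known results on quadratic dispersive systems}

\subsubsection{Isotropic Klein-Gordon systems}

For a single Klein-Gordon equation in dimension 3, global existence is due to Klainerman~\cite{K} and Shatah~\cite{S}. Germain~\cite{G1} treated two semilinear equations with different speeds. He assumed that resonances are \emph{separated}, meaning that no frequency produced by a space-time resonance feeds another one. He also pointed out that the resonant structure of this model should be typical of a large class of equations. The general system~(\ref{system}) is set up from this point of view in~\cite{G2}.

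Ionescu and Pausader~\cite{IP} removed the separation condition and treated quasilinear systems, assuming that the resonances are nondegenerate. Deng~\cite{D} then obtained global existence for~(\ref{KG}) with $G_j=c_j^2\operatorname{Id}$ and all speeds and masses. His treatment of degenerate resonances rests on the rotation vector fields.

\subsubsection{Other models}

Related ideas give global solutions for the Euler-Maxwell system, with one fluid~\cite{GM,IP} or two~\cite{GIP}, and for some systems in dimension 2~\cite{DIP,Z}. All these works concern explicit radial dispersion relations, whose resonant sets are computed case by case.

\subsubsection{General dispersion relations}

Bernicot and Germain~\cite{BG} described the interaction of two \emph{linear} waves with a generic, transversal, resonant structure. For the nonlinear problem, we are not aware of a global existence theorem for generic dispersion relations, nor for generic matrices $G_j$ in~(\ref{KG}).

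\subsection{Space-time resonances}

We follow the approach of Germain, Masmoudi and Shatah~\cite{GMS}; see also Gustafson, Nakanishi and Tsai~\cite{GNT}. A \emph{wave} is an index $\alpha=(j,\iota)$, with $\iota=\pm$; we call $j$ its \emph{species} and set $\bar\alpha=(j,-\iota)$. Let $u_{(j,+)}=u_j$ and $u_{(j,-)}=\bar u_j$. The dispersion relation of $u_\alpha$ is $\omega_\alpha(\xi)\eqdef\iota\,\omega_j(\iota\xi)$. Three waves define a phase and a space-time resonant set:
$$
\phi(\xi,\eta)=\phi_{\alpha\beta\gamma}(\xi,\eta)\eqdef-\omega_\alpha(\xi)+\omega_\beta(\eta)+\omega_\gamma(\xi-\eta),\qquad
\mathcal R\eqdef\{\phi=0,\ \partial_\eta\phi=0\}.
$$
One expects $\mathcal R$ to have dimension 2. Without rotational symmetry, three difficulties appear, and none of them can be removed by a small perturbation.
\begin{itemize}
\item The outcome frequencies $\xi$ and the source frequencies $\eta$, $\xi-\eta$ of $\mathcal R$ describe surfaces in $\R^3$. These surfaces may cross, and then separation fails.
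\item The Hessian $\partial_\eta^2\phi$ may degenerate along curves of $\mathcal R$.
\item The Hessian of $\omega_j$ may degenerate along surfaces, and have rank one at isolated points. Linear waves then have caustics, and decay more slowly than $t^{-3/2}$.
\end{itemize}

\subsection{Notations}

\begin{itemize}
\item $\jb x\eqdef\sqrt{1+|x|^2}$; $B_r$ is any ball of radius $r$; $|E|$ is the measure of $E$. Powers of $2\pi$ are omitted.
\item $\theta$ is smooth, radial, valued in $[0,1]$, equal to 1 on $B(0,1)$ and supported in $B(0,2)$.
\item $A$ and $R$ are powers of 2, at least 1. They measure distances and times respectively.
\item $Q_1\eqdef\operatorname{Id}$, and for $A\geq2$, $Q_A$ is the multiplication by $1-\theta(x/A)$. On the Fourier side, it is the convolution with a measure of bounded mass.
\item $\sum_R\chi_R=1$ is a smooth partition of unity on $[0,\infty)$, with $\chi_1$ supported in $[0,2]$ and, for $R\geq2$, $\chi_R=\chi(\cdot/R)$ supported in $[R/2,2R]$.
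\item $C$ denotes a constant which depends only on the system, and may change from line to line.
\end{itemize}

\section{Main results and ideas of the proof}

\subsection{Dispersion relations of finite type}

For a smooth map $F:\R^d\to\R^d$, define vector fields $V_i$ by $V_ig=\det(\nabla F_1,\dots,\nabla g,\dots,\nabla F_d)$, with $\nabla g$ in the $i$-th position. Set
$$
J_K[F]\eqdef\sum_{i=1}^d\sum_{k=1}^K|V_i^kF_i| .
$$
Thus $J_K[F](x)\neq0$ means that, for some $i$, the differentials of the $F_l$, $l\neq i$, are independent at $x$, and $F_i-F_i(x)$ vanishes to order at most $K$ along their common level curve.

If $F=\nabla g$ and $d=3$, this order of vanishing is the Milnor number. The condition then says that $g(y)-\nabla g(x)\cdot y$ has at $x$ a critical point of type $A_k$ with $k\leq K$: in suitable coordinates it reads $\pm y_1^2\pm y_2^2\pm y_3^{k+1}$, up to a constant~\cite{AGV}. Nondegenerate critical points are the case $k=1$.

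Let $\Gamma_j(\xi)$ be the matrix of cofactors of the Hessian of $\omega_j$. It vanishes where this Hessian has rank at most one.

\begin{df}
The family $(\omega_j)$ is \emph{of finite type} if there exist $K$, $C$ and $c>0$ such that, for all $j$ and $\xi$,
\begin{align}
\label{L1}&|\Gamma_j(\xi)|+\min_{|e|=1}|e\cdot\nabla\Gamma_j(\xi)|\geq c\jb\xi^{-C},\\
\label{L2}&J_K[\nabla\omega_j](\xi)\geq c\jb\xi^{-C}\min(1,|\Gamma_j(\xi)|)^C,
\end{align}
and, for all the phases $\phi=\phi_{\alpha\beta\gamma}$ and all $(\xi,\eta)$,
\begin{equation}\label{R}
\cD(\xi,\eta)\eqdef|\phi|+|\partial_\eta\phi|+|\partial_\xi\phi|\;J_K[\partial_\eta\phi]\;J_K[\nabla\omega_\gamma](\xi-\eta)\geq c\jb{(\xi,\eta)}^{-C}.
\end{equation}
Here $J_K[\partial_\eta\phi]$ is computed in the variable $\eta$, with $\xi$ fixed.
\end{df}

The first two conditions allow caustics of type $A_k$, and isolated points of rank one. The third one says that, on $\mathcal R$, the derivative $\partial_\xi\phi$ does not vanish and the relevant critical points are of type $A_k$. All these conditions may deteriorate polynomially at high frequencies.

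\subsection{The main theorem}

\begin{thm}\label{main}
Assume that (E) holds and that $(\omega_j)$ is of finite type. There exist an integer $N$ and constants $\delta,\varepsilon_0>0$ such that, if
$$
\varepsilon\eqdef\|u_0\|_{H^N}+\|\jb x^2u_0\|_2\leq\varepsilon_0,
$$
then~(\ref{system}) has a global solution, and for all $t\geq0$
$$
\|u(t)\|_{H^N}\lesssim\varepsilon,\qquad\|u(t)\|_{W^{N_0,\infty}}\lesssim\frac{\varepsilon}{\jb t^{1+\delta}}.
$$
Furthermore $u$ scatters: there exists $f^\infty\in H^N$ such that, for all $j$ and all $s<N$,
$$
\|u_j(t)-e^{it\omega_j(D)}f_j^\infty\|_{H^s}\longrightarrow0\qquad\mbox{as }t\to\infty.
$$
\end{thm}

\subsection{Genericity of the hypothesis}

Start from \emph{any} real tempered functions $\omega_1^0,\dots,\omega_n^0$. Pick $\mu>0$ as small, and $\ell\geq0$ as large, as desired, and set
\begin{equation}\label{random}
\omega_j(\xi)=\omega_j^0(\xi)+\mu\sum_{\nu\in\mathbb Z^3}\jb\nu^{-\ell}\,\theta(\xi-\nu)\,P_{j,\nu}(\xi-\nu).
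\end{equation}
The $P_{j,\nu}$ are polynomials of degree at most 22, whose coefficients are independent and uniformly distributed in $[-1,1]$. The perturbation and each of its derivatives are $O(\mu\jb\xi^{-\ell})$.

\begin{thm}\label{generic}
Almost surely, the family~(\ref{random}) is of finite type. Consequently, almost surely, the conclusion of Theorem~\ref{main} holds for every quadratic nonlinearity satisfying (E).
\end{thm}

For Klein-Gordon systems, it suffices to move the coefficients.

\begin{thm}\label{thmKG}
The family~(\ref{KGomega}) is of finite type, so that small solutions of~(\ref{KG}) are global and scatter as in Theorem~\ref{main}, in each of the following cases:
\begin{enumerate}
\item[(i)] the parameters $(m_j,G_j)_j$ lie outside a semialgebraic set of measure zero;
\item[(ii)] the masses are equal, and each $G_j-G_k$ is either zero or definite.
\end{enumerate}
\end{thm}

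Case (ii) contains the dispersion relations of~\cite{G1} for all speeds. On the other hand, Theorem~\ref{main} does not contain the theorem of~\cite{D}, which also covers exceptional masses and speeds. It does not apply either to dispersion relations with conical points, such as $|\xi|$. We make no attempt to optimize $N$ or $\delta$.

\subsection{Ideas of the proof}

\subsubsection{Volumes instead of stationary phase.}
Integrating over times $t\sim R$ restricts an interaction to the set $|\phi|\lesssim1/R$. If both waves start within a distance $A$ of the origin, with $\sqrt R\leq A\ll R$, it is also restricted to $|\partial_\eta\phi|\lesssim A/R$. We then take absolute values. What remains is a positive operator, which is controlled by the volumes of some sublevel sets. These volumes tolerate degenerate critical points, and it does not matter whether sources and outcomes meet.

\subsubsection{The norm.}
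Resonances produce Fourier transforms which concentrate near surfaces. Ionescu and Pausader~\cite{IP} recorded this by a bound on $r^{-2}\int_{B_r}|\widehat f|$ in one summand of a sum space, and we borrow this idea. In their norm, it comes with a weighted $L^2$ bound close to $\jb xf\in L^2$. Such a bound is sensitive to degenerate resonances, as explained in~\cite{D}, and we dispense with it. This is possible because the frequencies whose group velocity lies in a given ball $B_\rho$ fill a volume at most $\rho^2|\log\rho|$, even at the worst caustics. That is just enough for an integrable decay.

\subsubsection{Interactions with a distant wave.}
If one of the waves starts at a distance about $R$ or more, the positive operator is bounded on $L^1_\xi$, but gains nothing. The original operator gains a power of $R$ on $L^2$, thanks to the decay of the other wave. By interpolation, it gains on $L^p_\xi$ for $p$ slightly above 1. We therefore propagate an $L^p_\xi$ norm with a slightly stronger weight, and use this surplus to control the other norms.

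\subsubsection{The dependence on time, and the high frequencies.}
We do not perform a normal form transformation. Instead, we write the profile as an average of slowly modulated, time-independent profiles, plus a remainder which is very small in $L^2$. This is in the spirit of the transference principle for $X^{s,b}$ spaces. As in~\cite{G1}, frequencies above a small power of $t$ are handled by the $H^N$ norm, so that polynomial losses in the frequency are harmless.

\section{Examination of the resonances}

Until the Appendix, $(\omega_j)$ is of finite type. In this section $M\geq2$ bounds the frequencies, and $\delta_0\in(0,1/K]$ is a constant which depends only on the family $(\omega_j)$.

\subsection{The equation in Fourier space}

The profiles $f_\alpha\eqdef e^{-it\omega_\alpha(D)}u_\alpha$ solve
\begin{equation}\label{duhamel}
\partial_t\widehat{f_\alpha}(t,\xi)=\sum_{\beta,\gamma}\int e^{it\phi_{\alpha\beta\gamma}(\xi,\eta)}m_{\alpha\beta\gamma}(\xi,\eta)\widehat{f_\beta}(t,\eta)\widehat{f_\gamma}(t,\xi-\eta)\,d\eta,
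\end{equation}
with tempered symbols $m_{\alpha\beta\gamma}$. The set of phases has the symmetries
\begin{equation}\label{sym}
\phi_{\alpha\beta\gamma}(\xi,\eta)=\phi_{\alpha\gamma\beta}(\xi,\xi-\eta)=\phi_{\bar\beta\bar\alpha\gamma}(-\eta,-\xi).
\end{equation}
We may thus exchange the two inputs. Also, any statement valid for all the phases remains true if the roles of $\xi$ and $\eta$ are exchanged. We drop the indices from now on.

\subsection{Caustics}

\begin{lem}\label{caustic}
For all $v\in\R^3$, $\rho>0$ and $t\geq1$,
\begin{align}
\label{vol}&\big|\{|\xi|\leq M:\ |\nabla\omega(\xi)-v|\leq\rho\}\big|\lesssim M^C\rho^2\log(2+1/\rho),\\
\label{disp}&\Big|\int e^{it(\omega(\xi)-v\cdot\xi)}\theta(\xi/M)\,d\xi\Big|\lesssim M^Ct^{-1-\delta_0}.
\end{align}
\end{lem}

\begin{proof}
By a partition of unity, it suffices to work in a closed ball $B$ of radius $M^{-C}$. Let $\xi_*$ minimize $|\Gamma|$ on $B$. By~(\ref{L1}), either $|\Gamma|\geq M^{-C}$ on $B$, or $|\Gamma(\xi)-\Gamma(\xi')|\geq M^{-C}|\xi-\xi'|$ on $B$. In both cases
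\begin{equation}\label{gamma}
|\Gamma(\xi)|\geq M^{-C}|\xi-\xi_*|\qquad\mbox{on }B.
\end{equation}

\underline{The volume bound.} We prove more: in any orthonormal coordinates, if $\rho'\leq\rho$,
\begin{equation}\label{aniso}
\big|\{\xi\in B:\ |\partial_1\omega-v_1|\leq\rho,\ |\partial_i\omega-v_i|\leq\rho'\mbox{ for }i=2,3\}\big|\lesssim M^C\rho\rho'\log(2+1/\rho').
\end{equation}
The part of $B$ where $|\xi-\xi_*|\leq\rho'$ has an acceptable volume. For $d\geq\rho'$ dyadic, cover the shell $|\xi-\xi_*|\sim d$ by $M^C$ balls of radius $M^{-C}d$. By~(\ref{gamma}), on each of them a fixed $2\times2$ minor of the Hessian has size at least $M^{-C}d$. If the radius is small enough, the two corresponding components of $\nabla\omega$ are injective on the corresponding coordinate planes. Each of these planes then meets our set, within the small ball, in an area $\lesssim M^C\rho\rho'/d$. Integrating in the third coordinate gives $M^C\rho\rho'$, and we sum over $d$.

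\medskip
\underline{The decay bound.} Let $d=t^{-a}$, where $a>0$ is small. If $|\Gamma(\xi_*)|\leq d$, use the cut-off $\theta((\xi-\xi_*)/d)$ to split the integral into an inner and an outer part. Otherwise, consider the whole integral as an outer part.

On the outer part $|\Gamma|\geq M^{-C}d$, so that $J_K[\nabla\omega]\geq(d/M)^C$ by~(\ref{L2}). Lemma~\ref{ibp} restricts the integral to $|\nabla\omega-v|\leq M^Ct^{-1/2+a}$. By Lemma~\ref{sublevel}, this set has a volume $\lesssim M^Ct^{Ca}t^{-1-1/(2K)}$, which is acceptable if $a$ is small enough.

For the inner part, diagonalize the Hessian at $\xi_*$. Since $|\Gamma(\xi_*)|\leq d$, two eigenvalues are $O(d^{1/2})$. We may thus assume that $|\partial_i\nabla\omega|\lesssim M^Cd^{1/2}$ for $i=2,3$ on the domain of integration. Partition this domain smoothly into boxes of dimensions $t^{-1/2}\times t^{-1/2+a/4}\times t^{-1/2+a/4}$. When a box is rescaled to the unit cube, the derivatives of order at least 2 of $t(\omega-v\cdot\xi)$ become $O(M^C)$. Integrating by parts, the box contributes $O(t^{-10})$ unless the rescaled gradient is $O(M^Ct^{a/16})$ throughout, that is unless
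$$
|\partial_1\omega-v_1|\lesssim M^Ct^{-\frac12+\frac a{16}},\qquad|\partial_i\omega-v_i|\lesssim M^Ct^{-\frac12-\frac{3a}{16}}\quad(i=2,3).
$$
By~(\ref{aniso}), these boxes fill a volume $\lesssim M^Ct^{-1-a/9}$.
\end{proof}

\subsection{Volume of the nearly resonant sets}

For $\lambda\in\R$ and $\rho>0$, let
$$
W_\rho\eqdef\{(\xi,\eta):\ |\xi|,|\eta|\leq M,\ |\phi-\lambda|\leq\rho,\ |\partial_\eta\phi|\leq\rho\}.
$$

\begin{lem}\label{resvol}
There exists $C_1$ such that the following holds for $|\lambda|\leq M^{-C_1}$.

(i) If $\rho\leq M^{-C_1}$, then $|\partial_\xi\phi|\geq M^{-C}$ on $W_\rho$.

(ii) For every $\eta$, $\ |\{\xi:(\xi,\eta)\in W_\rho\}|\lesssim M^C\rho^{2+\delta_0}$.

(iii) For every $\xi$ and every ball $B_r$, $\ |\{\eta\in B_r:(\xi,\eta)\in W_\rho\}|\lesssim M^C\rho^2\min(r,\rho^{\delta_0})$.

(iv) For every ball $B_r$, $\ |\{(\xi,\eta)\in W_\rho:\xi\in B_r\}|\lesssim M^Cr^2\rho^{3+\delta_0}$.
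\end{lem}

\begin{proof}
If $\rho\geq M^{-C_1}$, then (ii), (iii) and (iv) are trivial, so we assume the opposite. For $C_1$ large, (\ref{R}) shows that each of $|\partial_\xi\phi|$, $J_K[\partial_\eta\phi]$ and $J_K[\nabla\omega_\gamma](\xi-\eta)$ is at least $M^{-C}$ on $W_\rho$. This gives (i). Next, cover $W_\rho$ by $M^C$ balls of radius $M^{-C}$ centered on it. Since $\partial_\eta\phi=\nabla\omega_\beta(\eta)-\nabla\omega_\gamma(\xi-\eta)$, Lemma~\ref{sublevel} applied to $\nabla\omega_\gamma$ gives (ii). Applied to $\eta\mapsto\partial_\eta\phi$, it gives (iii).

For (iv), consider $\Psi^i\eqdef(\phi,\partial_\eta\phi)$ as a map of the four variables $(\xi_i,\eta)$. We claim that
\begin{equation}\label{claim}
\partial_\eta\phi=0,\quad\partial_{\xi_i}\phi\neq0,\quad J_K[\partial_\eta\phi]\neq0\qquad\Longrightarrow\qquad J_K[\Psi^i]\neq0.
\end{equation}
Indeed, after relabeling, $\partial_{\eta_1}\phi$ and $\partial_{\eta_2}\phi$ have independent differentials in $\eta$. They vanish on a regular curve $\eta(s)$, along which $\partial_{\eta_3}\phi$ vanishes to the exact order $k\leq K$. Hence $\phi$ varies by $O(s^{k+1})$ along this curve. Now $\phi$, $\partial_{\eta_1}\phi$ and $\partial_{\eta_2}\phi$ have independent differentials in $\R^4$. Their common level curve is therefore within $O(s^{k+1})$ of $(\xi_i,\eta(s))$, and $\partial_{\eta_3}\phi$ vanishes on it to the order $k$. This proves~(\ref{claim}).

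Apply Lemma~\ref{loja} to the functions $|\partial_\xi\phi|J_K[\partial_\eta\phi]$ and $|\partial_\eta\phi|+\sum_iJ_K[\Psi^i]$ of the jet of $\phi$. After increasing $C_1$, we find that on each small ball there is an index $i$ with $J_K[\Psi^i]\geq M^{-C}$. By Lemma~\ref{sublevel} in dimension 4, the sections of $W_\rho$ in the variables $(\xi_i,\eta)$ have, in this ball, a measure $\lesssim M^C\rho^{3+\delta_0}$. The two other coordinates of $\xi$ range over an area $\lesssim r^2$.
\end{proof}

\subsection{Bounds on the associated positive operators}

Assume that $M\leq\sqrt R$ and $|\lambda|\leq M^{-C_1}$, with $C_1$ increased if necessary. Set
$$
\cK(\xi,\eta)\eqdef R\,\one_{\{|\phi-\lambda|\leq M/R\}}\one_{\{|\xi|,|\eta|\leq M\}}.
$$
Write $\cK=\sum_d\cK_d$, where $d\in[R^{-1/2},1]$ is dyadic and $|\partial_\eta\phi|\sim d$ on the support of $\cK_d$. For the smallest value of $d$ we only require $|\partial_\eta\phi|\lesssim d$, and for the largest one $|\partial_\eta\phi|\gtrsim d$. Define $\cK=\sum_d\cK^d$ in the same way, using $\partial_\xi\phi$. Finally, let $\cK_{\leq\rho}\eqdef\cK\one_{\{|\partial_\eta\phi|\leq\rho\}}$.

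\begin{lem}\label{kernel}
(i) For every ball $B_r$,
$$
\sup_\xi\int_{B_r}\cK_d\,d\eta+\sup_\eta\int_{B_r}\cK^d\,d\xi\lesssim M^C\min\Big(\frac{r^2}d,\,r,\,d^{\delta_0}\Big).
$$
In particular, $\sup_\xi\int\cK\,d\eta+\sup_\eta\int\cK\,d\xi\lesssim M^C$.

\smallskip
(ii) If $R^{-1/2}\leq\rho\leq M^{-C_1}$, then
$$
\sup_\xi\int\cK_{\leq\rho}\,d\eta\lesssim M^C\rho^{\delta_0},\qquad\sup_\eta\int\cK_{\leq\rho}\,d\xi\lesssim M^C\rho^{1+\delta_0}.
$$

(iii) For the same $\rho$, and every ball $B_r$ with $r\leq1$, we have $\int_{B_r}\cK_{\leq\rho}\,d\xi\leq w(\eta)$, where $w$ is constant on the cubes of a grid of mesh $\rho$, and
$$
\|w\|_\infty\lesssim M^Cr^2,\qquad\|w\|_1\lesssim M^Cr^2\rho^{2+\delta_0}.
$$
\end{lem}

\begin{proof}
\underline{Assertion (i).} By~(\ref{sym}), it suffices to treat $\cK_d$. Suppose first that $r\leq d$. For the smallest $d$, the integral is $\lesssim Rr^3\lesssim r^2/d$. For the others, cover the support by $M^C$ balls of radius $M^{-C}r$. On each of them, $\phi$ has a derivative $\gtrsim d$ in a fixed direction, and integrating first in this direction gives $M^Cr^2/d$.

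Suppose now that $r\geq d$. The $d$-neighbourhood of the support of $\cK_d$ is contained in $W_{M^Cd}$, defined with $2M$ in place of $M$. By Lemma~\ref{resvol} (iii), the support of $\cK_d(\xi,\cdot)$ in $B_r$ is covered by $\lesssim M^Cd^{-1}\min(r,d^{\delta_0})$ balls of radius $d$. Each of them contributes $\lesssim M^Cd$, by the previous case.

\medskip
\underline{Assertion (ii).} The first bound follows from (i) by summing over $d\lesssim\rho$. For the second one, Lemma~\ref{resvol} (i) and the argument above give
\begin{equation}\label{slab}
\int_{B_s}\cK_{\leq\rho}\,d\xi\lesssim M^Cs^2\qquad\mbox{for every ball $B_s$ with $s\lesssim1$}.
\end{equation}
By Lemma~\ref{resvol} (ii), the support of $\cK_{\leq\rho}(\cdot,\eta)$ is covered by $\lesssim M^C\rho^{\delta_0-1}$ balls of radius $\rho$. Apply~(\ref{slab}) to each of them.

\medskip
\underline{Assertion (iii).} Tile $\R^3$ by cubes of side $\rho$. On a cube $q$, let $w$ be the supremum over $\eta\in q$ of $\int_{B_r}\cK_{\leq\rho}\,d\xi$. The bound on $\|w\|_\infty$ is~(\ref{slab}). Let $n(q)$ be the number of cubes $q'$ meeting $B_r$ such that $q'\times q$ meets the support of $\cK_{\leq\rho}$. By~(\ref{slab}), $w\lesssim M^C\min(r,\rho)^2n(q)$ on $q$. The products $q'\times q$ lie in $W_{M^C\rho}\cap\{\xi\in B_{r+2\rho}\}$, so Lemma~\ref{resvol} (iv) gives
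$$
\sum_qn(q)\lesssim M^C\rho^{-6}\max(r,\rho)^2\rho^{3+\delta_0}.
$$
Multiplying by $\rho^3\min(r,\rho)^2$ yields the bound on $\|w\|_1$.
\end{proof}

\section{Proof of the main theorem}

\subsection{The constants and the norms}

We set
$$
p=1+\frac{\delta_0}4,\qquad\sigma=\frac{\delta_0}{24},\qquad\delta_1=\frac{\delta_0}{100},\qquad\delta_2=\frac{\delta_0^2\delta_1}{100},\qquad\delta_3=\frac{\delta_0\delta_2}{20}.
$$
Then we choose $\delta_4$ very small with respect to $\delta_3$, and finally $N$ such that $N\delta_4$ is very large. The constants $C$ do not depend on $\delta_4$ or $N$; the constants implicit in $\lesssim$ may.

For functions $b$ of the frequency, define
$$
\|b\|_{\mathcal M}\eqdef\sup_{B_r}\frac1{r^2}\int_{B_r}|b|,\qquad Y\eqdef L^2+\mathcal M,
$$
$$
\|b\|_A\eqdef A^{1+2\delta_1}\|b\|_p+A^{\delta_1}\|b\|_\infty+A^{1+\delta_1}\|b\|_Y .
$$
The norms of $L^p$, $L^\infty$ and $Y$ are monotone in $|b|$, invariant by translation, and dominated by the norm of $L^1\cap L^\infty$. If $w\geq0$ is constant on the cubes of a grid of mesh $\rho$, then
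\begin{equation}\label{Yw}
\int|b|\,w\lesssim\|b\|_Y\big(\|w\|_2+\rho^{-1}\|w\|_1\big).
\end{equation}
In particular, if the $\rho$-neighbourhood of a set $E$ has a measure at most $\kappa\rho^2$, then
\begin{equation}\label{YE}
\int_E|b|\lesssim\|b\|_Y\,\rho\,(\kappa^{1/2}+\kappa).
\end{equation}

Suppose that $u$ exists, and is small in $H^N$, on an interval $[0,T_*]$. Fix a dyadic number $A_*\geq100(1+T_*)$. From now on $A\leq A_*$; this makes all the norms finite, and no constant will depend on $A_*$. Let
$$
\|g\|_Z\eqdef\sup_A\|\widehat{Q_Ag}\|_A .
$$
Interpolating between $L^p$ and $L^\infty$ gives
\begin{equation}\label{ZL2}
\|Q_Ag\|_2\lesssim A^{-1/2}\|g\|_Z .
\end{equation}
The data satisfy $\|Q_Au_0\|_1\lesssim\varepsilon A^{-1/2}$ and, by interpolation with $H^N$, $\|Q_Au_0\|_{H^2}\lesssim\varepsilon A^{-3/2}$. Therefore $\|u_0\|_Z\lesssim\varepsilon$.

\subsection{The a priori estimate}

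Let $\psi$ be smooth, equal to 0 on $(-\infty,0]$ and to 1 on $[1,\infty)$. Rather than the profile itself, we estimate in $Z$ its smoothed increments
$$
F^T_{R,\tau}\eqdef\int_0^\infty a_{R,T}(t)\,e^{-i\tau t}\,\partial_tf(t)\,dt,\qquad a_{R,T}(t)\eqdef\chi_R(t)\,\psi\Big(\frac{T-t}{R^\sigma}\Big).
$$
They only involve times $t\leq T$. For $T\leq T_*$, define
\begin{align*}
X(T)\eqdef\;&\sup_{t\leq T}\|u(t)\|_{H^N}&&\mbox{(regularity)}\\
+\,&\sup_{t\leq T}\,\sup_A\,(A+t)^{1+\delta_0/8}\|Q_A\partial_tf(t)\|_2&&\mbox{(slow variation)}\\
+\,&\sup_{T'\leq T}\,\sup_R\,\sup_{|\tau|\leq R^{-\sigma/2}}R^{\delta_3}\|F^{T'}_{R,\tau}\|_Z&&\mbox{(localization).}
\end{align*}

\begin{prop}\label{apriori}
We have $X(0)\lesssim\varepsilon$. If $\varepsilon_1\eqdef\varepsilon+X(T)\leq1$, then
$$
X(T)\lesssim\varepsilon+\varepsilon_1^{3/2}\qquad\mbox{and}\qquad\|u(t)\|_{W^{N_0,\infty}}\lesssim\varepsilon_1\jb t^{-1-\delta_0\delta_1/4}\quad\mbox{for }t\leq T.
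$$
\end{prop}

\subsection{From the a priori estimate to the theorem}

By~(\ref{duhamel}), $\partial_t\widehat f$ is continuous in time with values in $L^1\cap L^\infty$. Only finitely many $A$ and $R$ contribute to $X$, so $X$ is continuous. For $\varepsilon$ small, Proposition~\ref{apriori} and a continuity argument give $X(T_*)\lesssim\varepsilon$, uniformly in $T_*$. By (E), the solution is global, and it satisfies the stated bounds. Finally, $\partial_tf\in L^1_tL^2_x$, so $f(t)$ converges in $L^2$. Being bounded in $H^N$, it converges in $H^s$ for $s<N$.

\section{Proof of the a priori estimate}

\subsection{Conventions}\label{conv}

Each estimate below involves a large scale $L$, which is equal to $R$ unless stated otherwise. Set
$$
\Lambda\eqdef L^{\delta_4},\qquad\Pi\eqdef\theta(D/\Lambda).
$$
We write $a\lessapprox b$ if $a\lesssim\Lambda^Cb$; thus $\log L\lessapprox1$. A term is \emph{negligible} if its Fourier transform is $O(L^{-20})$ in $L^1\cap L^\infty$, times the product of the norms of its arguments.

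Let $m_\Lambda\eqdef m\,\theta(2\eta/\Lambda)\,\theta(2(\xi-\eta)/\Lambda)$, and
$$
\cB_t(g,g')\eqdef\cF^{-1}\int e^{it\phi}m_\Lambda(\xi,\eta)\,\widehat g(\eta)\,\widehat{g'}(\xi-\eta)\,d\eta .
$$
The part of~(\ref{duhamel}) removed by this truncation is $O(\Lambda^{C-N}\|u\|_{H^N}^2)$ in $L^1\cap L^\infty$. It is negligible, so we replace $\partial_tf$ by $\cB_t(f,f)$. The kernel of $T_{m_\Lambda}$ has an $L^1$ norm $\lessapprox1$. Hence
\begin{equation}\label{holder}
\|\cB_t(g,g')\|_2\lessapprox\|g\|_2\,\|\Pi e^{it\omega(D)}g'\|_\infty,\qquad\|\cF\cB_t(g,g')\|_\infty\lessapprox\|g\|_2\|g'\|_2,
\end{equation}
and the two arguments may be exchanged. On the ball $|\xi|\leq2\Lambda$, we will use that $\|b\|_1\lessapprox\|b\|_p\lessapprox\|b\|_2$. Finally, we write $g_A\eqdef(Q_A-Q_{2A})g$; this function is supported in $|x|\leq4A$.

\subsection{Decay of linear waves}

\begin{lem}\label{decay}
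Let $\|g\|_Z\leq1$, $t\sim R$, and let $A_0\sim R^{\delta_0/3}$ be dyadic. Then
$$
\|\Pi e^{it\omega(D)}(1-Q_{A_0})g\|_\infty\lessapprox R^{-1-\delta_0/2},\qquad\|\Pi e^{it\omega(D)}g\|_\infty\lessapprox R^{-1-\delta_0\delta_1/3}.
$$
\end{lem}

\begin{proof}
The first bound follows from~(\ref{disp}), since $\|(1-Q_{A_0})g\|_1\lesssim A_0^{3/2}$. Next, $Q_Rg$ contributes $\lessapprox\|\widehat{Q_Rg}\|_p\leq R^{-1-2\delta_1}$.

There remain the $g_A$ with $A_0\leq A<R$. Let $\rho=\Lambda^C\max(A/R,R^{-1/2})$. By Lemma~\ref{ibp}, up to $O(R^{-10})$,
$$
|\Pi e^{it\omega(D)}g_A(x)|\lesssim\int_E|\widehat{g_A}|,\qquad E=\{|\xi|\leq2\Lambda:\ |\nabla\omega(\xi)+x/t|\leq\rho\}.
$$
By~(\ref{vol}), the $\rho$-neighbourhood of $E$ has a measure $\lessapprox\rho^2$. If $A\leq\sqrt R$, the $L^\infty$ norm of $\widehat{g_A}$ gives the bound $\rho^2A^{-\delta_1}$. If $A\geq\sqrt R$, (\ref{YE}) gives the bound $\rho A^{-1-\delta_1}$. Both are $\lessapprox R^{-1}A^{-\delta_1}$, and we sum over $A\geq A_0$.
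\end{proof}

\subsection{The bilinear estimate for time-independent profiles}

The next proposition is the main step of the proof. Fix $\widetilde\chi\in\mathcal C_0^\infty(\frac14,4)$, equal to 1 on $[\frac12,2]$.

\begin{prop}\label{bilinear}
Let $R$ be large, $|\lambda|\lesssim R^{-\sigma/2}$, and $\|g\|_Z,\|g'\|_Z\leq1$. Then
$$
I(g,g')\eqdef\int\widetilde\chi(t/R)\,e^{-i\lambda t}\,\cF\cB_t(g,g')\,dt\qquad\mbox{satisfies}\qquad\|I(g,g')\|_R\lessapprox R^{-5\delta_3}.
$$
\end{prop}

We apply Lemmas~\ref{resvol} and~\ref{kernel} with $M=4\Lambda$. The condition on $\lambda$ holds since $\delta_4$ is small. Integrating in $t$, and using that $\|\widehat{g'}\|_\infty\lesssim1$, we get up to negligible terms
\begin{equation}\label{positive}
|I(g,g')(\xi)|\lessapprox\int\cK(\xi,\eta)\,|\widehat g(\eta)|\,d\eta.
\end{equation}
Since $I$ is supported in $|\xi|\leq2\Lambda$, it is enough to test its $\mathcal M$ norm on balls of radius $r\leq1$.

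Let $A_1\sim R^{1/2}$ and $A_2\sim R^{1-\delta_2}$ be dyadic. Decompose both arguments as
$$
g=(1-Q_{A_1})g+\sum_{A_1\leq A<A_2}g_A+Q_{A_2}g .
$$
Each piece is bounded in $Z$, and there are $\lessapprox1$ pairs of pieces. By~(\ref{sym}), we may assume that the first argument is the piece lying farther from the origin.

\subsubsection{The first wave is distant}

Here the first argument is $Q_{A_2}g$; we denote $b$ its Fourier transform, restricted to $|\eta|\leq\Lambda$. Then
\begin{equation}\label{tail}
\|b\|_1+\|b\|_p\lessapprox R^{-1-2\delta_1+2\delta_2},\qquad\|b\|_Y\lesssim R^{-1-\delta_1+2\delta_2}.
\end{equation}

\underline{The $L^\infty$ norm.} Since $\cK\leq R$, we have $\|I\|_\infty\lessapprox R\|b\|_1\lessapprox R^{-2\delta_1+2\delta_2}$.

\medskip
\underline{The $L^p$ norm.} Consider the linear map $b\mapsto I$. Its norm on $L^1$ is $\lessapprox1$, by~(\ref{positive}) and Lemma~\ref{kernel} (i). Its norm on $L^2$ is $\lessapprox R^{-\delta_0\delta_1/3}$, by~(\ref{holder}) and Lemma~\ref{decay}. Since $2/p'\geq2\delta_0/5$, the Riesz-Thorin theorem gives
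$$
\|I\|_p\lessapprox R^{-\frac2{15}\delta_0^2\delta_1}R^{-1-2\delta_1+2\delta_2}\leq R^{-1-2\delta_1-\delta_2}.
$$

\underline{The $Y$ norm.} Fix a ball $B_r$, with center $\xi_0$ and radius $r\leq1$. By~(\ref{positive}),
$$
\int_{B_r}|I|\lessapprox\sum_d\int|b|\,w_d,\qquad w_d(\eta)\eqdef\int_{B_r}\cK^d\,d\xi .
$$
Let $s=\max(r,d)$. Lemma~\ref{kernel} (i) gives $w_d\lessapprox r^2/s$. If $\eta$ is within a distance $s$ of the support of $w_d$, then $|\phi-\lambda|+|\partial_\xi\phi|\lessapprox s$ at $(\xi_0,\eta)$. By Lemma~\ref{resvol} (ii), with the roles of $\xi$ and $\eta$ exchanged, these $\eta$ fill a volume $\lessapprox s^{2+\delta_0}$. Using either~(\ref{YE}) or the $L^1$ norm of $b$, we obtain
\begin{align*}
\frac1{r^2}\int|b|\,w_d&\lessapprox\min\big(s^{\delta_0/2}\|b\|_Y,\ s^{-1}\|b\|_1\big)\\
&\lessapprox R^{-1-\delta_1+2\delta_2}\min\big(s^{\delta_0/2},\ s^{-1}R^{-\delta_1}\big)\leq R^{-1-\delta_1+2\delta_2-\delta_0\delta_1/3}.
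\end{align*}
Summing over $d$ bounds $\|I\|_{\mathcal M}$. Altogether $\|I\|_R\lessapprox R^{-\delta_2}$, which is more than needed.

\subsubsection{The first wave is at an intermediate distance}

Here the first argument is $g_A$, with $A_1\leq A<A_2$, and the second one is supported in $|x|\lesssim A$. Apply Lemma~\ref{ibp} to the integral in $\eta$. Up to a negligible term, it allows us to insert a cut-off to $|\partial_\eta\phi|\leq\rho$, where $\rho=\Lambda^CA/R$. This cut-off does not depend on $t$. We may therefore integrate in $t$ as before, and~(\ref{positive}) holds with $\cK_{\leq\rho}$ in place of $\cK$.

Since $\rho\lessapprox R^{-\delta_2}$, assertions (ii) and (iii) of Lemma~\ref{kernel} apply. Using Schur's test for the $L^p$ norm, and~(\ref{Yw}) for the $\mathcal M$ norm, we find
$$
\|I\|_\infty\lessapprox\rho^{\delta_0}A^{-\delta_1},\qquad\|I\|_p\lessapprox\rho^{\frac{1+\delta_0}p}A^{-1-2\delta_1},\qquad\|I\|_{\mathcal M}\lessapprox\rho^{1+\frac{\delta_0}2}A^{-1-\delta_1}.
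$$
Consequently
$$
\|I\|_R\lessapprox\Big(\frac AR\Big)^{\delta_0-\delta_1}+\Big(\frac AR\Big)^{\frac{1+\delta_0}p-1-2\delta_1}+\Big(\frac AR\Big)^{\frac{\delta_0}2-\delta_1}\lesssim\Big(\frac AR\Big)^{\delta_0/4}\lesssim R^{-5\delta_3}.
$$

\subsubsection{Both waves are close to the origin}

Here both arguments are supported in $|x|\lesssim\sqrt R$. We argue as in the previous case, with $\rho=\Lambda^CR^{-1/2}$, but we only use that $\widehat g$ is bounded. Lemma~\ref{kernel} (ii) and (iii) give
$$
\|I\|_\infty\lessapprox R^{-\delta_0/2},\qquad\|I\|_1+\|I\|_{\mathcal M}\lessapprox R^{-1-\delta_0/2}.
$$
By interpolation, $\|I\|_p\lessapprox R^{-(1+\delta_0/2)/p}\leq R^{-1-\delta_0/5}$. Hence $\|I\|_R\lessapprox R^{2\delta_1-\delta_0/5}$, and Proposition~\ref{bilinear} is proved.

\subsection{Freezing the profile}

We now return to the solution, under the assumptions of Proposition~\ref{apriori}.

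\begin{lem}\label{freeze}
For every $R$, we can write on $[0,T]\cap\operatorname{supp}\chi_R$
$$
f(t)=g(t)+h(t),\qquad g(t)=\int e^{i\tau t}g^\tau\,d\nu(\tau).
$$
Here $\nu$ is a positive measure of mass $\lesssim1$, supported in $|\tau|\lesssim R^{-\sigma/2}$, the $g^\tau$ do not depend on time, and
\begin{equation}\label{gh}
\|g^\tau\|_Z\lesssim\varepsilon_1,\qquad\|Q_Ah(t)\|_2\lesssim\varepsilon_1(A+R)^{-1-\delta_0/12}\quad\mbox{for all }A.
\end{equation}
\end{lem}

\begin{proof}
If $R$ is bounded, take $g=f(0)$ and use the bound on $\partial_tf$. Otherwise, write
$$
f(t)=f(0)+\sum_{R'\leq2R}\int_0^t\chi_{R'}(s)\,\partial_sf\,ds.
$$
The terms with $R'\leq R/16$ are equal to $F^T_{R',0}$. Their sum, together with $f(0)$, is $O(\varepsilon_1)$ in $Z$; it goes into $g$, with $\tau=0$.

In each of the five remaining terms, replace $\one_{\{s\leq t\}}$ by $k(t-s)$, where
$$
k(y)\eqdef\psi\Big(\frac y{(R')^\sigma}-1\Big)\,\theta\Big(\frac y{4R}\Big).
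$$
This only modifies the integrand for $0\leq t-s\leq2(R')^\sigma$. After applying $Q_A$, the error is $\lesssim\varepsilon_1R^\sigma(A+R)^{-1-\delta_0/8}$ in $L^2$, and it goes into $h$. If $k(t-s)\neq0$, then $T-s\geq(R')^\sigma$, and $\chi_{R'}(s)=a_{R',T}(s)$. The modified term is therefore
$$
\int\widehat k(\tau)\,e^{i\tau t}\,F^T_{R',\tau}\,d\tau .
$$
For every $l$, we have
\begin{equation}\label{khat}
|\widehat k(\tau)|\lesssim\min(R,|\tau|^{-1})\,\jb{R^\sigma\tau}^{-l}.
\end{equation}
The range $|\tau|>(R')^{-\sigma/2}$ thus goes into $h$, by the bound on $\partial_sf$. The other range goes into $g$, since $\|\widehat k\|_1\lesssim\log R$ and $\|F^T_{R',\tau}\|_Z\lesssim\varepsilon_1R^{-\delta_3}$.
\end{proof}

\subsection{Estimate for $u$ in $W^{N_0,\infty}$ and in $H^N$}

Let $t\in[0,T]\cap\operatorname{supp}\chi_R$, with $R$ large. Apply Lemma~\ref{decay} to $g(t)$ and Bernstein's inequality to $h(t)$. This gives
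\begin{equation}\label{Linfty}
\|\Pi u(t)\|_\infty+\|\Pi e^{it\omega(D)}g(t)\|_\infty\lessapprox\varepsilon_1R^{-1-\delta_0\delta_1/3}.
\end{equation}
Taking $N_0$ derivatives of $\Pi u$ costs $\Lambda^{N_0}$. The part $(1-\Pi)u$ is controlled by the $H^N$ norm, and so is $u$ for bounded times. We obtain the decay stated in Proposition~\ref{apriori}. Then~(\ref{energy}) gives $\|u(t)\|_{H^N}\lesssim\varepsilon+\varepsilon_1^{3/2}$.

\medskip
The two other terms of $X(T)$ involve a distance $A$ and a time scale $R$. If both are bounded, the $H^N$ norm gives the bound $\varepsilon_1^2$. Otherwise, we distinguish two regions.

\subsection{Estimates for $\partial_tf$ and $F$ in the region $A\leq R^{1+\delta_3}$}

Here $L=R$, and we make no use of the cut-off $Q_A$. Write
\begin{equation}\label{split}
\cB_t(f,f)=\cB_t(g,g)+\cB_t(h,f)+\cB_t(g,h).
\end{equation}

\subsubsection{The terms containing $h$}

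By~(\ref{holder}), (\ref{gh}) and~(\ref{Linfty}), the Fourier transforms of the last two terms are
\begin{equation}\label{hterms}
\lessapprox\varepsilon_1^2L^{-2-\delta_0/12}\quad\mbox{in }L^2\cap L^p,\qquad\lessapprox\varepsilon_1^2L^{-1-\delta_0/12}\quad\mbox{in }L^\infty.
\end{equation}
After integration over a time interval of length $\lesssim L$, they are $\lessapprox\varepsilon_1^2L^{2\delta_1-\delta_0/12}\leq\varepsilon_1^2L^{-5\delta_3}$ in the norm $\|\cdot\|_L$.

\subsubsection{The estimate for $\partial_tf$}

Split the first argument of $\cB_t(g,g)$ into $Q_{A_0}g$ and $(1-Q_{A_0})g$, with $A_0$ as in Lemma~\ref{decay}. Put the first piece in $L^2$, using~(\ref{ZL2}), and the linear evolution of the second one in $L^\infty$. By~(\ref{holder}) and Lemma~\ref{decay},
$$
\|\cB_t(g,g)\|_2\lessapprox\varepsilon_1^2\big(R^{-\delta_0/6}R^{-1}+R^{-1-\delta_0/2}\big).
$$
Together with~(\ref{hterms}), this gives $\|Q_A\partial_tf\|_2\lessapprox\varepsilon_1^2R^{-1-\delta_0/6}$. This suffices, since $(A+t)^{1+\delta_0/8}\lesssim R^{1+\delta_0/8+2\delta_3}$.

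\subsubsection{The estimate for $F$}

Let $T'\leq T$ and $|\tau|\leq R^{-\sigma/2}$. We need to estimate $\int a_{R,T'}(t)e^{-i\tau t}\cB_t(g(t),g(t))\,dt$. Write
$$
a_{R,T'}(t)=\widetilde\chi(t/R)\int\widehat{a_{R,T'}}(s)\,e^{ist}\,ds .
$$
The function $\widehat{a_{R,T'}}$ satisfies~(\ref{khat}). Its $L^1$ norm is thus $\lessapprox1$, and the range $|s|>R^{-\sigma/2}$ is negligible. Insert the formula of Lemma~\ref{freeze} for both arguments; it makes sense for all $t$. We obtain an average, of total mass $\lessapprox1$, of terms $I(g^{\tau'},g^{\tau''})$ with $\lambda=\tau-s-\tau'-\tau''=O(R^{-\sigma/2})$. Proposition~\ref{bilinear}, and the bound on the terms containing $h$, give
$$
\|\cF(Q_AF^{T'}_{R,\tau})\|_A\lesssim R^{2\delta_3}\|\cF F^{T'}_{R,\tau}\|_R\lessapprox\varepsilon_1^2R^{-3\delta_3}.
$$
The left-hand side is therefore $\lesssim\varepsilon_1^2R^{-\delta_3}$, as desired.

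\subsection{Estimates for $\partial_tf$ and $F$ in the region $A>R^{1+\delta_3}$}

Here $L=A$. By Lemma~\ref{local}, up to a negligible term,
$$
Q_A\cB_t(f,f)=Q_A\cB_t(Q_{A/8}f,Q_{A/8}f).
$$
By Lemma~\ref{freeze} and~(\ref{ZL2}),
$$
\|\cF(\Pi Q_{A/8}g)\|_1+\|\cF(\Pi Q_{A/8}f)\|_1\lessapprox\varepsilon_1A^{-1-2\delta_1},\qquad\|Q_{A/8}f\|_2\lesssim\varepsilon_1A^{-1/2}.
$$
Thus~(\ref{holder}) gives $\|Q_A\partial_tf\|_2\lessapprox\varepsilon_1^2A^{-3/2}$, which is enough. At $t=0$ we may take $g=f(0)$ and $h=0$, so this argument also proves that $X(0)\lesssim\varepsilon$.

To estimate $F$, use the splitting~(\ref{split}), with $Q_{A/8}$ applied to all the arguments. The terms containing $h$ again satisfy~(\ref{hterms}). For the remaining one, we take absolute values and use that the convolution with an $L^1$ function is bounded for $\|\cdot\|_A$:
$$
\|\cF\cB_t(Q_{A/8}g,Q_{A/8}g)\|_A\lessapprox\|\cF(\Pi Q_{A/8}g)\|_1\,\|\cF(Q_{A/8}g)\|_A\lessapprox\varepsilon_1^2A^{-1-2\delta_1}.
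$$
The time interval has a length $\lesssim R\leq A$. Hence $\|\cF(Q_AF^{T'}_{R,\tau})\|_A\lessapprox\varepsilon_1^2A^{-5\delta_3}$, and this norm is $\lesssim\varepsilon_1^2R^{-\delta_3}$. This completes the proof of Proposition~\ref{apriori}, and of Theorem~\ref{main}.

\section{Auxiliary tools}

\subsection{Semialgebraic functions}

A positive, nonincreasing, semialgebraic function of $M\in[2,\infty)$ is bounded from below by $M^{-C}$ for some $C$~\cite[Section 2.6]{BCR}. This gives the following form of the \L ojasiewicz inequality.

\begin{lem}\label{loja}
Let $P_1,P_2\geq0$ be continuous semialgebraic functions on $\R^D$, such that $P_1$ vanishes wherever $P_2$ does. There exists $C$ such that, for $M\geq2$, the conditions $|z|\leq M$ and $P_1(z)\geq1/M$ imply $P_2(z)\geq M^{-C}$.
\end{lem}

\begin{proof}
Consider the minimum of $P_2$ on the compact set $\{|z|\leq M,\ P_1\geq1/M\}$, as a function of $M$.
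\end{proof}

\subsection{Sublevel sets}

\begin{lem}\label{sublevel}
Let $F:\R^d\to\R^d$ have its derivatives of order $1,\dots,K+1$ bounded by $M\geq2$ on $B(x_0,1)$, and assume that $J_K[F](x_0)\geq1/M$. There exists $C=C(d,K)$ such that, for all $v\in\R^d$, $\rho\leq1$ and all balls $B_r$,
$$
\big|\{x\in B(x_0,M^{-C})\cap B_r:\ |F(x)-v|\leq\rho\}\big|\lesssim M^C\rho^{d-1}\min(r,\rho^{1/K}).
$$
\end{lem}

\begin{proof}
We may assume that $|V_d^kF_d(x_0)|\gtrsim1/M$ for some $k\leq K$. Then $|V_d(x_0)|\geq M^{-C}$. The components of $V_d$ are the maximal minors of the differential of $(F_1,\dots,F_{d-1})$. By the inverse function theorem, a flow box of $V_d$ containing $B(x_0,M^{-C})$ therefore carries coordinates $(F_1,\dots,F_{d-1},s)$ in which $V_d=\partial_s$. The Jacobian of these coordinates is $V_ds=1$.

If the box is small enough, $|\partial_s^kF_d|\gtrsim1/M$ on it, and $V_d$ is close to $V_d(x_0)$. On each flow line, the set where $|F_d-v_d|\leq\rho$ has a measure $\lesssim(M\rho)^{1/k}$, by the one-dimensional sublevel set estimate of van der Corput. The time spent in $B_r$ is $\lesssim M^Cr$. It remains to integrate in $F_1,\dots,F_{d-1}$.
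\end{proof}

\subsection{Non-stationary phase}

\begin{lem}\label{ibp}
Let $A,M,t\geq1$. Assume that $|\nabla^ka|\lesssim_kA^k$ for $k\geq0$, and that $|\nabla^k\Phi|\lesssim_kM$ on the support of $a$ for $k\geq2$. If $\epsilon>0$ and $\rho\geq t^\epsilon M\max(A/t,t^{-1/2})$, then for every $l$
$$
\Big|\int e^{it\Phi}a\,\big[1-\theta(2\nabla\Phi/\rho)\big]\Big|\lesssim t^{-l}\,|\operatorname{supp}a|.
$$
\end{lem}

\begin{proof}
Integrate by parts repeatedly with $\frac{\nabla\Phi\cdot\nabla}{it|\nabla\Phi|^2}$. Each step gains a factor $\frac{A+M+M/\rho}{t\rho}\lesssim t^{-\epsilon}$.
\end{proof}

The derivative bounds hold for $a=\widehat g$ if $\widehat g$ is bounded and $g$ is supported in $|x|\lesssim A$, by Bernstein's inequality.

\subsection{Localization of pseudo-products}

\begin{lem}\label{local}
In the notation of Section~\ref{conv}, let $L=A$ be large and $\jb t^{1+\delta_3}\lesssim A$. For $g,g'\in L^2$, the difference $Q_A\cB_t(g,g')-Q_A\cB_t(Q_{A/8}g,Q_{A/8}g')$ is negligible.
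\end{lem}

\begin{proof}
We have $\cB_t(g,g')(x)=\iint k(x-y,x-z)g(y)g'(z)\,dy\,dz$, where $k$ is the inverse Fourier transform of $e^{it\phi}m_\Lambda$ in the variables $(\eta,\xi-\eta)$. Each derivative of this symbol costs $\jb t\Lambda^C\lesssim A^{1-\delta_3/4}$. Hence $k$ and its derivatives are $O(|(y,z)|^{-l})$ for $|(y,z)|\geq A/2$, for every $l$. In the difference under consideration, $|x|\geq A$ and $\min(|y|,|z|)\leq A/4$, so only this part of $k$ appears. The difference is thus $O(A^{-20}\|g\|_2\|g'\|_2)$ in $L^1\cap H^2$, which controls its Fourier transform in $L^\infty\cap L^1$.
\end{proof}

\appendix

\section{Genericity of the finite type condition}

\subsection{A quantitative transversality lemma}

We need a version of Thom's transversality theorem with polynomial bounds. Let $(\omega_j)$ be given by~(\ref{random}). Let $U$ be a Euclidean space of dimension $b$. Consider at most three linear maps $\zeta_a:U\to\R^3$, and species $j_a$. For $x\in U$, let $\mathcal J(x)$ be the collection of the jets of order 6 of $\omega_{j_a}$ at $\zeta_a(x)$. Let $s(x)$ be the minimum of 1 and of the distances $|\zeta_a(x)-\zeta_{a'}(x)|$, for $a\neq a'$ with $j_a=j_{a'}$.

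\begin{lem}\label{thom}
Let $\mathfrak B$ be a semialgebraic set of codimension $k>b$ in the space of such collections. Almost surely, there exist $c,C>0$ such that
$$
\operatorname{dist}(\mathcal J(x),\mathfrak B)\geq c\,\big(s(x)/\jb x\big)^C\qquad\mbox{for all }x\in U.
$$
\end{lem}

\begin{proof}
For $M$ dyadic, let $U_M=\{\jb x\leq M,\ s(x)\geq1/M\}$, and fix $x\in U_M$. Let $\nu_a$ be a lattice point closest to $\zeta_a$, so that $\theta(\cdot-\nu_a)=1$ near $\zeta_a$. Consider the product of a polynomial of degree 6 by the factors $|\xi-\zeta_{a'}|^8$, where $a'\neq a$ and $j_{a'}=j_a$. It has a degree at most 22. Its jet vanishes at these $\zeta_{a'}$, and can be prescribed at $\zeta_a$, with coefficients $\lesssim M^C$ times the size of the prescribed jet.

The linear map from the coefficients of the $P_{j_a,\nu_a}$ to $\mathcal J(x)$ thus has a right inverse of norm $\lesssim M^C$. Conditioning on the other coefficients, we see that $\mathcal J(x)$ has a density $\lesssim M^C$. Moreover $|\mathcal J(x)|\lesssim M^C$.

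The set $\mathfrak B$ is contained in an algebraic set of codimension $k$. By Wongkew's theorem~\cite{W}, for $\epsilon\leq1$, the $\epsilon$-neighbourhood of such a set has a volume $\lesssim M^C\epsilon^k$ in a ball of radius $M^C$. Hence $\operatorname{dist}(\mathcal J(x),\mathfrak B)\leq2\epsilon$ with probability $\lesssim M^C\epsilon^k$.

Now $\mathcal J$ has a Lipschitz constant $\lesssim M^C$ on $\{\jb x\leq M\}$. Using a net of $\lesssim M^C\epsilon^{-b}$ points of $U_M$, the probability that $\operatorname{dist}(\mathcal J,\mathfrak B)\leq\epsilon$ somewhere on $U_M$ is $\lesssim M^C\epsilon^{k-b}$. Take for $\epsilon$ a large negative power of $M$, and apply the Borel-Cantelli lemma. Since the sets $U_M$ increase with $M$, the conclusion follows.
\end{proof}

Combining this with Lemma~\ref{loja}, we obtain the following principle. \emph{If a continuous semialgebraic function $P\geq0$ of the jets vanishes only in codimension larger than $b$, then almost surely $P(\mathcal J(x))\geq c(s(x)/\jb x)^C$.}

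\subsection{Proof of Theorem~\ref{generic}}

We take $K=5$, so that only jets of order 6 are involved.

\subsubsection{Some codimensions}

Consider jets of functions $g$ of three variables. The Hessian has corank one in codimension 1, and corank at least two in codimension 3. In corank one, the splitting lemma reduces $g$ to a function of one variable. The $k$-th derivative of this function is the $k$-th derivative of $g$ along the kernel of the Hessian, plus a function of the lower order derivatives. Its vanishing is thus one more independent condition. Therefore:
\begin{itemize}
\item the set $\{\mbox{corank one},\ J_5[\nabla g]=0\}$ has codimension 5;
\item the set $\{J_5[\nabla g]=0\}$ has codimension 3;
\item the latter also has codimension 3 among even jets. Indeed the reduced function is then even, and in corank one its derivatives of order 4 and 6 must vanish.
\end{itemize}
These conditions only involve derivatives of order at least 2.

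\subsubsection{The conditions~(\ref{L1}) and~(\ref{L2})}

Here $b=3$, and there is a single point. The Hessian vanishes in codimension 6, and has rank one in codimension 3. In rank one, $e\mapsto e\cdot\nabla\Gamma$ is injective if and only if the restrictions of the three matrices $\partial_i\nabla^2\omega$ to the kernel of the Hessian are linearly independent. This is a nontrivial polynomial condition on the third derivatives: it holds for $y_1^2+y_2^3+y_3^3+y_1y_2y_3$. The left-hand side of~(\ref{L1}) thus vanishes in codimension 4, and~(\ref{L1}) holds almost surely.

Next, let $\mathfrak B$ be the closure of $\{\Gamma\neq0,\ J_5=0\}$, which has codimension 5. Almost surely, the jet of $\omega_j$ at $\xi$ stays at a distance at least $c\jb\xi^{-C}$ from $\mathfrak B$. Lemma~\ref{loja}, with $P_1=|\Gamma|\operatorname{dist}(\cdot,\mathfrak B)$ and $P_2=J_5$, gives~(\ref{L2}).

\subsubsection{The condition~(\ref{R}) away from coincidences}

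Denote $(j_a,\iota_a)$, $a=1,2,3$, the waves $\bar\alpha,\beta,\gamma$. Define $\zeta_a$ by $(\iota_1\zeta_1,\iota_2\zeta_2,\iota_3\zeta_3)=(-\xi,\eta,\xi-\eta)$, and let $v_a=\nabla\omega_{j_a}(\zeta_a)$. Then
$$
\phi=\sum_a\iota_a\,\omega_{j_a}(\zeta_a),\qquad\partial_\eta\phi=v_2-v_3,\qquad\partial_\xi\phi=v_3-v_1 .
$$
View $\cD$ as a function of three independent jets. Its vanishing requires the four conditions $\phi=0$, $v_2=v_3$, together with one of
\begin{equation}\label{three}
v_1=v_3,\qquad J_5[\partial_\eta\phi]=0,\qquad J_5[\nabla\omega_\gamma]=0 .
\end{equation}
Each of these adds 3 to the codimension. Since $7>6$, almost surely
\begin{equation}\label{off}
\cD(x)\geq c\,\big(s(x)/\jb x\big)^C\qquad\mbox{for all }x=(\xi,\eta).
\end{equation}

\subsubsection{The condition~(\ref{R}) at coincidences}

It remains to examine the three-dimensional subspaces $U=\{\zeta_a=\zeta_{a'}\}$, where $j_a=j_{a'}$. Call $a''$ the third index. We claim that, almost surely, $\cD\geq c\jb x^{-C}$ on $U$.

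If $\iota_a=-\iota_{a'}$, then $\zeta_{a''}=0$ on $U$. Thus $|\phi|=|\omega_{j_{a''}}(0)|$, a constant which is almost surely nonzero.

If $\iota_a=\iota_{a'}$, then $\zeta_{a''}=\pm2\zeta_a$ on $U$. At the origin, $|\phi|=|2\omega_{j_a}(0)\pm\omega_{j_{a''}}(0)|$ is almost surely nonzero, which settles a neighbourhood of the origin. Outside of it, we use the principle above with $b=3$ and the two points $\zeta_a,\zeta_{a''}$, which are now separated.
\begin{itemize}
\item If $\{a,a'\}\neq\{2,3\}$, the equations $\phi=0$ and $v_2=v_3$ are four independent conditions on the two jets.
\item If $\{a,a'\}=\{2,3\}$, then $v_2=v_3$ on $U$. Up to a sign and a constant, $\phi(\xi,\eta+y)$ equals $\omega_{j_2}(\zeta_2+y)+\omega_{j_2}(\zeta_2-y)$, whose jet is an arbitrary even jet. The equation $\phi=0$, together with one of the conditions~(\ref{three}), again gives codimension 4.
\end{itemize}
This proves the claim.

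The local Lipschitz constant of $\cD$ grows polynomially. Hence the lower bound extends to the points within a distance $c\jb x^{-C}$ of one of the subspaces $U$. At all the other points $s(x)\gtrsim\jb x^{-C}$, and~(\ref{off}) applies. This proves~(\ref{R}), and Theorem~\ref{generic}.

\subsection{Proof of Theorem~\ref{thmKG}}

\subsubsection{Reduction}

We write $G_\beta,m_\beta$ for the parameters of the species of $\beta$. If $E_\beta=\omega_\beta(\eta)$ and $v=\nabla\omega_\beta(\eta)$, then
\begin{equation}\label{shell}
\eta=E_\beta G_\beta^{-1}v,\qquad m_\beta^2=E_\beta^2\,(1-v\cdot G_\beta^{-1}v),\qquad\nabla^2\omega_\beta(\eta)=\frac{G_\beta-v\otimes v}{E_\beta}.
\end{equation}
This Hessian is definite, with determinant $m_\beta^2\det G_\beta/E_\beta^5$. Thus~(\ref{L1}) and~(\ref{L2}) hold, and $J_K[\nabla\omega_\gamma]$ does not vanish.

At a point of $\mathcal R$, the waves $\beta$ and $\gamma$ have the same $v$, and $E_\alpha\eqdef\omega_\alpha(\xi)=E_\beta+E_\gamma\neq0$. Moreover
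$$
\xi=(E_\beta G_\beta^{-1}+E_\gamma G_\gamma^{-1})v,\qquad\partial_\eta^2\phi=\frac{G_\beta-v\otimes v}{E_\beta}+\frac{G_\gamma-v\otimes v}{E_\gamma}.
$$
It suffices to show that, at every point of $\mathcal R$:
\begin{enumerate}
\item[(a)] $\partial_\xi\phi\neq0$;
\item[(b)] $\partial_\eta^2\phi$ has rank at least 2;
\item[(c)] the critical point of $\phi(\xi,\cdot)$ is isolated.
\end{enumerate}
Indeed, since $\phi$ is analytic, (b) and (c) imply that the critical point is of type $A_k$ for some $k$. The equation $J_K[\partial_\eta\phi]=0$ is a polynomial system in $\xi$, $\eta$, the three energies and their inverses, and this system increases with $K$. By Hilbert's basis theorem, one value of $K$ works on the whole of $\mathcal R$. Then $\cD$ is continuous, semialgebraic and positive, and~(\ref{R}) follows by considering its minimum on balls.

Observe finally that if $\beta$ and $\gamma$ have the same mass and the same matrix, then $|E_\beta|=|E_\gamma|$. Since $E_\alpha\neq0$, this forces $E_\beta=E_\gamma$. Then $\partial_\eta^2\phi$ is definite, and (b) and (c) hold.

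\subsubsection{Generic parameters}

We first discard the parameters for which, for some $j\neq k$, either $m_j=2m_k$, or $\det(G_j-G_k)=0$, or $G_jG_k^{-1}$ has a multiple eigenvalue. Below, we use~(\ref{shell}) to take $v$ and the energies as variables in place of the masses, and we count dimensions.

\medskip
\underline{Property (a).} If it fails, the three waves share the same $v$, and
\begin{equation}\label{comoving}
E_\alpha=E_\beta+E_\gamma,\qquad E_\alpha G_\alpha^{-1}v=E_\beta G_\beta^{-1}v+E_\gamma G_\gamma^{-1}v .
\end{equation}
Suppose that the three species are distinct. If $v\neq0$, these are four independent conditions on $(E_\alpha,G_\alpha)$; if $v=0$, we again have four conditions. Since $v$ only adds three variables, the parameters lie in a set of positive codimension.

Suppose that two species coincide, and call $k$ this species. The two corresponding energies have the same modulus, so the third one has twice this modulus, and belongs to a species $j\neq k$. Then~(\ref{comoving}) gives $(G_j^{-1}-G_k^{-1})v=0$. Hence $v=0$ and $m_j=2m_k$, which was discarded.

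\medskip
\underline{Property (b).} We may assume that $\beta$ and $\gamma$ have different species. If (b) fails, then $\partial_\eta^2\phi=\pm e\otimes e$ for some $e\in\R^3$. This expresses $G_\beta$, and then the 14 parameters $(m_\beta,m_\gamma,G_\beta,G_\gamma)$, in terms of the 14 variables $(G_\gamma,E_\beta,E_\gamma,v,e)$. We need one more condition, which comes from $\phi=0$.

If $\alpha$ belongs to a third species, this equation determines $m_\alpha$ in terms of $G_\alpha$ and these variables. Otherwise, we may assume that $\alpha$ has the species of $\beta$. Then $E_\alpha^2-\xi\cdot G_\beta\xi=E_\beta^2-\eta\cdot G_\beta\eta$, that is
$$
2E_\beta\big(1-v\cdot G_\gamma^{-1}v\big)+E_\gamma\big(1-G_\gamma^{-1}v\cdot G_\beta G_\gamma^{-1}v\big)=0 .
$$
The left-hand side is a rational function of the 14 variables. It is not identically zero, since it equals $2E_\beta+E_\gamma$ for $v=0$. In both cases, the parameters lie in a set of positive codimension.

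\medskip
\underline{Property (c).} Again $\beta$ and $\gamma$ have different species. If (c) fails, the curve selection lemma~\cite{BCR} gives an arc of critical points of $\phi(\xi,\cdot)$, along which $\phi=0$. On this arc $\xi$ and $E_\alpha$ are constant, $v$ is not, and
$$
\big(E_\beta G_\beta^{-1}+(E_\alpha-E_\beta)G_\gamma^{-1}\big)v=\xi,\qquad E_\beta^2\,(1-v\cdot G_\beta^{-1}v)=m_\beta^2 .
$$
Suppose that $E_\beta$ is not constant. The first equation then defines $v$ as a rational function of $E_\beta$, which is regular at 0 because $E_\alpha\neq0$. The second equation becomes an identity between rational functions, and it fails at $E_\beta=0$.

Suppose that $E_\beta$ is constant. Since $G_\beta G_\gamma^{-1}$ has simple eigenvalues, the first equation confines $v$ to a line. The second one then leaves at most two values of $v$, a contradiction. This proves case (i).

\subsubsection{Equal masses}

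Suppose that~(\ref{comoving}) holds. One of the three energies has a modulus equal to the sum of the two other moduli. Take the scalar product of the second equation with $v$: the quantity $v\cdot G^{-1}v$ for this wave is a convex combination of the two others. Since the masses are equal, (\ref{shell}) shows that its energy is, in modulus, at most the larger of the two others. This contradiction proves (a).

If $E_\beta$ and $E_\gamma$ have the same sign, $\partial_\eta^2\phi$ is definite. If not, then $G_\beta\neq G_\gamma$, say $G_\beta>G_\gamma$. By~(\ref{shell}), $|E_\beta|\leq|E_\gamma|$, so that
$$
\frac{G_\beta-v\otimes v}{|E_\beta|}>\frac{G_\gamma-v\otimes v}{|E_\gamma|},
$$
and $\partial_\eta^2\phi$ is again definite. This gives (b) and (c), and proves case (ii).

\end{document}
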